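# The Verlinde/Grassmannian correspondence in all ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pullback identifies nonabelian theta functions on a curve with the cohomology of the theta bundle on a derived Quot scheme. In virtual dimension zero, this lifts Witten's identity between Verlinde numbers and Gromov–Witten invariants of Grassmannians to a natural isomorphism, in every rank and genus. The proof computes neither side. It rests on a vanishing theorem at the critical level. We also prove the K-theoretic conjecture of Ruan and Zhang in all ranks, after a necessary correction to its range of degrees, and settle a conjecture and a question of Sinha and Zhang.

## 1. Introduction

### 1.1. Previous results

Following Gepner, Vafa and Intriligator, Witten [W] argued that the Verlinde theory of $U(n)$ at level $(l,n+l)$ is the quantum cohomology of $\mathrm{Gr}(n,n+l)$. Ruan and Zhang [RZ] ask for a conceptual proof that does not rest on explicit computation. As a step towards it, they conjecture that GL Verlinde numbers equal K-theoretic quasimap invariants of $\mathrm{Gr}(n,N)$ for large $N$. The best previous results that I know are these.

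* Witten's *numerical* identity is a theorem; see Agnihotri [Ag], Belkale [Be], Marian–Oprea [MO1, MO2] and Oudompheng [Ou]. It is obtained by comparing explicit descriptions of the two rings, or the Verlinde and Vafa–Intriligator formulas. For general data, the identity then implies that theta functions restrict isomorphically to a finite reduced Quot scheme. This is how strange duality was proved.
* Ruan and Zhang prove their conjecture for $n\le2$ and $d>2g-2+k$, under further conditions on the $k$ insertions. They use the flips of Thaddeus [Th].
* Halpern-Leistner and Fernandez Herrero [HF] compare cohomology on stacks of gauged maps and on their semistable loci. Their isomorphism requires a high power of the line bundle defining stability, so it does not apply to theta bundles on Quot schemes.
* Sinha and Zhang [SZ] compute Euler characteristics of Schur bundles on Quot schemes. Gautam, Lin and Sinha [GLS] compute many cohomology groups when the curve is $\mathbb P^1$.

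### 1.2. Notation

Let $C$ be a smooth connected projective complex curve of genus $g\ge0$. Let $\mathrm{Bun}=\mathrm{Bun}_{n,d}$ be the stack of vector bundles of rank $n$ and degree $d$, with universal bundle $E$. Let $\mathrm{Bun}^{\ge c}$ be the quasi-compact open substack where $\mu_{\min}(E)\ge c$. For a family $F$ of perfect complexes on $C$, put
$$\mathsf H(F)=R\pi_*F,\qquad \mathsf D(F)=\det R\pi_*F,$$
where $\pi$ is the projection along $C$.

For a vector bundle $V$ of rank $N$ on $C$, let $Q$ be the derived Quot scheme of subsheaves $E^\vee\subset V$ with $E\in\mathrm{Bun}$. Its virtual dimension is
$$\operatorname{vd}Q=Nd+n\deg V+n(N-n)(1-g).$$
Cohomology is always taken on the derived scheme. Thus $\chi(Q,-)$ is the virtual Euler characteristic. When the Quot scheme has the expected dimension, $R\Gamma(Q,-)$ is its ordinary cohomology.

### 1.3. Witten's correspondence

Let $N=n+l$ with $l\ge0$. Fix distinct points $p_1,\dots,p_k$, partitions $\lambda^1,\dots,\lambda^k$ in the $n\times l$ box, and complete flags $V_i^\bullet$ in the fibres $V_{p_i}$.

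Let $\mathrm{Bun}^{\rm fl}$ parametrize bundles $E$ with complete flags $S_i^1\subset\dots\subset S_i^n=E^\vee_{p_i}$. Let $Z$ be the derived scheme of points of $Q$ together with such flags, subject to the Schubert conditions
$$S_i^a\ \text{ maps into }\ V_i^{\,l+a-\lambda^i_a}\qquad\text{for all } i,a.$$
Then $\operatorname{vd}Z=\operatorname{vd}Q-\sum|\lambda^i|$. For a line bundle $A$ on $C$, define
$$\mathcal L=\mathsf D(E)^{-l}\otimes\mathsf D(\det E\otimes\det V\otimes A)^{-1},\qquad 
\Theta=\mathcal L\otimes\bigotimes_{i,a}(S_i^a/S_i^{a-1})^{-\lambda^i_a}.$$
This is the parabolic theta bundle of level $(l,n+l)$.

**Theorem A.** *Let $V$ and the flags be arbitrary.*

1. *If $H^0(A)=0$ and $\operatorname{vd}Z=n\,h^1(A)$, then pullback is an isomorphism*
$$R\Gamma(\mathrm{Bun}^{\rm fl},\Theta)\xrightarrow{\ \sim\ }R\Gamma(Z,\Theta).$$
2. *If moreover $\operatorname{vd}Z=0$, both sides are concentrated in degree $0$, and*
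$$\dim H^0(\mathrm{Bun}^{\rm fl},\Theta)=\int_{[Q]^{\rm vir}}\prod_i s_{\lambda^i}(\xi_1,\dots,\xi_n),$$
*where the $\xi_a$ are the Chern roots of $E_x$ for a point $x\in C$. For general $V$ and flags, $Z$ is a finite set of reduced points and the isomorphism is evaluation at these points.*
3. *If $\deg A=g-1$, then for every symmetric polynomial $\varphi$, viewed as a virtual representation of $GL_n$,*
$$\chi\big(Q,\mathcal L\otimes\varphi(E_x)\big)=\int_{[Q]^{\rm vir}}\varphi(1+\xi_1,\dots,1+\xi_n).$$

For trivial $V$, the integrals in (2) are the fixed-domain Gromov–Witten invariants of $\mathrm{Gr}(n,n+l)$ [BDW, MOP]. So (2) is Witten's identity, and (1) explains it: a theta function can be prescribed freely on the space of maps being counted, and is determined by its values there. Part (3) identifies the K-theoretic and cohomological invariants at this level.

Part (1) is new for special $V$ or flags, and in positive virtual dimension. In the finite reduced case, what is new is the proof, which uses no closed formula, factorization rule or degeneration of $C$.

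The hypothesis $H^0(A)=0$ is needed. If $l=k=0$, $d=-\deg V$ and $\deg A=g-1$, then $Z$ is a point. Riemann's theta function gives a nonzero section of $\Theta$, which vanishes at $Z$ exactly when $A$ is effective.

### 1.4. The Ruan–Zhang conjecture

Now let $\lambda^1,\dots,\lambda^k\in\mathbb Z^n$ be any dominant weights. Assume that $e=l(1-g)+(ld-\sum|\lambda^i|)/n$ is an integer. Put
$$\mathcal V=\mathsf D(E)^{-l}\otimes(\det E_{x})^e\otimes\bigotimes_i\mathbb S_{\lambda^i}(E_{p_i}),\qquad \sigma=\sum_i(\lambda^i_1-\lambda^i_n).$$
For weights of level at most $l$, the number $\chi(\mathrm{Bun},\mathcal V)$ is the GL Verlinde number (see §6.3).

**Theorem B.** *Let $\deg V=0$ and $N\ge n+l>0$. Suppose that*
$$(n+l)\big(d-n(g-1)\big)>(n-1)\max\{0,\ \sigma-n(g-1)\}.\tag{1}$$
*Then pullback $R\Gamma(\mathrm{Bun},\mathcal V)\to R\Gamma(Q,\mathcal V)$ is an isomorphism.*

This gives [RZ, Conjecture 1.1] in every rank, in the range (1). That range does not depend on $N$. It is exactly the conjectured range $d>n(g-1)$ when $\sigma\le n(g-1)$, and for $n=2$ it contains the range proved in [RZ]. With many insertions the conjectured range is too large: §6.3 gives a counterexample in which the two sides of (1) are equal.

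### 1.5. Critical level and level zero

The main step towards Theorem A is the following vanishing theorem. Call
$$\mathsf H(E\otimes B_1)\otimes\dots\otimes\mathsf H(E\otimes B_j),\qquad j\ge0,\quad B_i\in D^b(C),$$
a *monomial*. A complex is *polynomial* if it lies in the thick subcategory generated by the monomials. Polynomial complexes are closed under tensor products, and they include $\mathbb S_\nu(E_x)$ for every partition $\nu$. Put
$$\mathcal K_A(E)=\mathsf D(E)^{\operatorname{rk}E}\otimes\mathsf D(\det E\otimes A)^{-1}.$$
On bundles with fixed determinant, this is the square root of the canonical bundle.

**Theorem C.** *If $H^0(A)=0$ and $P$ is polynomial, then $R\Gamma(\mathrm{Bun}_{n,d}^{\ge c},\mathcal K_A\otimes P)=0$ for all $n\ge1$, $d$ and $c$. In particular, this holds on the semistable locus.*

The proof of Theorem B also gives the following.

**Theorem D.** *Let $V=\mathcal O^N$ with $N\ge n$.*

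1. *Let $C=\mathbb P^1$ and $d\ge0$. Then $H^*(Q,\mathbb S_\nu(E_x^\vee))=0$ for every nonempty partition $\nu$ with $\nu_1\le d+N-n$.*
2. *Let $g\ge1$ and $d>n(g-1)$, and let $\phi:Q\to\mathrm{Pic}^d(C)$ be the determinant map. Then $R\phi_*\mathcal O_Q=\mathcal O_{\mathrm{Pic}}$. Moreover, put $B^{[d]}=\mathsf H(B\otimes V/E^\vee)$ for a vector bundle $B$ on $C$. If $|\nu|<d-n(g-1)$, then*
$$H^*(Q,\mathbb S_\nu B^{[d]})\cong\mathbb S_\nu H^*(C,V\otimes B)\otimes{\textstyle\bigwedge^*}H^1(\mathcal O_C).$$

Part (1) was conjectured in [SZ, §1] and proved in part in [GLS]. Part (2) answers a question in [SZ, §1], since $Q$ has the expected dimension for large $d$. It also gives a higher-genus counterpart of [GLS, Theorem 1.1].

**Method.** The Quot scheme is open in a stack of pairs whose cohomology is visibly that of $\mathrm{Bun}$. We show that the complement has no local cohomology. The use of weights for this purpose is due to Teleman [Te], and was developed by Teleman–Woodward [TW] and Halpern-Leistner [HL]. The passage to a smooth model by twisting $V$ is used in [RZ].

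Weights suffice for Theorems B and D, once the stratification is chosen correctly. They do not suffice for Theorem A in positive genus. There we observe that every boundary stratum sits exactly at the critical level, and we apply Theorem C. That theorem was suggested by the Beilinson–Drinfeld theory of opers, but its proof does not use that theory.

## 2. Preliminaries

### 2.1. Determinants

We ignore constant one-dimensional factors. We use Deligne's isomorphism [De, §7]: for families $F,G$ of vector bundles on $C$,
$$\mathsf D(F\otimes G)\cong\mathsf D(F)^{\operatorname{rk}G}\otimes\mathsf D(G)^{\operatorname{rk}F}\otimes\langle\det F,\det G\rangle.\tag{2}$$
The pairing $\langle\ ,\ \rangle$ is bimultiplicative, and $\langle L,\mathcal O(x)\rangle\cong L_x$. In particular, when $l=N-n$,
$$\mathcal L\cong\mathcal K_A(E)\otimes\mathsf D(E\otimes V)^{-1}.\tag{3}$$

### 2.2. Weights and the stack of pairs

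The scalar automorphisms of $E$ decompose each quasi-coherent complex on an open substack of $\mathrm{Bun}$ by *weight*. A summand of nonzero weight has no cohomology. The complex $\mathsf H(E\otimes B)$ has weight $1$, and $\mathsf D(E\otimes B)$ has weight $\chi(E\otimes B)$. On a product of two stacks with universal bundles $G$ and $F$, we similarly speak of $G$-weights and $F$-weights.

Let
$$p:\mathfrak M=\operatorname{Spec}\operatorname{Sym}\big(\mathsf H(E\otimes V)^\vee\big)\to\mathrm{Bun}$$
be the derived stack of pairs $(E,\ s:V^\vee\to E)$. The open locus where $s$ is generically surjective is $Q$. Its tangent complex is $R\mathrm{Hom}(E^\vee,V/E^\vee)$, which gives the usual obstruction theory.

If $\mathcal F$ is a perfect complex of weight $w$ on $\mathrm{Bun}$, then
$$R\Gamma(\mathfrak M,\mathcal F)=R\Gamma\big(\mathrm{Bun},\mathcal F\otimes\operatorname{Sym}^w\mathsf H(E\otimes V)^\vee\big).\tag{4}$$
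This is zero for $w<0$. For $w=0$, pullback identifies it with $R\Gamma(\mathrm{Bun},\mathcal F)$.

We compute on $\mathfrak M$ using *smooth models*. Let $V'=V(D)$ for an effective divisor $D$. Over the quasi-compact open substack where $H^1(E\otimes V')=0$, let $\mathcal M'$ be the total space of the vector bundle $\mathsf H(E\otimes V')$. Over that open substack, $\mathfrak M$ is the derived zero locus in $\mathcal M'$ of the tautological section of
$$W=\mathsf H(E\otimes V'/V).$$
Its structure sheaf is therefore the Koszul complex with terms $\bigwedge^iW^\vee$.

### 2.3. Null sets

Let $\mathcal F$ be a complex on a stack, and let $Y$ be a locally closed subset. Choose an open set $O$ in which $Y$ is closed. We call $Y$ *null* for $\mathcal F$ if $R\Gamma(O,\mathcal F)\to R\Gamma(O\setminus Y,\mathcal F)$ is an isomorphism. By excision, this does not depend on $O$.

A *stratification* is a well-ordered partition into locally closed sets whose initial unions are relatively open. We use four standard facts.

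**(N1)** If $Y'\subset Y$ is closed and two of $Y'$, $Y$, $Y\setminus Y'$ are null, so is the third.

**(N2)** An increasing union of relatively open null sets is null, because cohomology on an increasing union of open sets is the homotopy limit. By transfinite induction, a set stratified by null sets is null.

**(N3)** Let $Y$ be a smooth locally closed substack of a smooth stack of finite type, with normal bundle $\mathcal N$. Then $Y$ is null for a perfect complex $\mathcal F$ if
$$R\Gamma(Y,\mathcal F\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N)=0\qquad\text{for all } j\ge0.$$
Indeed, the local cohomology sheaf of $\mathcal O$ along $Y$ has an exhaustive filtration by pole order with graded pieces $\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N$. On stacks of finite type, cohomology commutes with filtered colimits of complexes that are uniformly bounded below.

**(N4)** If $Y\subset\mathcal M'$ is null for every $\mathcal F\otimes\bigwedge^iW^\vee$, then $Y\cap\mathfrak M$ is null for $\mathcal F$ on $\mathfrak M$.

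## 3. Local cohomology along strata of extensions

### 3.1. Stacks of extensions

Let $T$ be a smooth stack of finite type carrying a family $G$ of bundles of rank $n-m$ and degree $d-f$. Let $U\subset\mathrm{Bun}_{m,f}$ be a quasi-compact open substack, with universal bundle $F$. Let
$$\rho:\mathcal E\to T\times U$$
be the stack of extensions $0\to G\to E\to F\to0$.

Represent $\mathsf H(F^\vee\otimes G)$ by a complex of vector bundles $I^0\to I^1$. Then $\mathcal E=[I^1/I^0]$, so $\mathcal E$ is smooth. The Chevalley–Eilenberg complex and Serre duality give
$$R\rho_*\mathcal O=\bigoplus_{j\ge0}\operatorname{Sym}^j\mathsf H(F\otimes G^\vee\otimes\omega_C).\tag{5}$$

Call a complex on $\mathrm{Bun}$ *tautological* if it is a tensor product of factors of these kinds:

* powers of $\mathsf D(E)$;
* line bundles pulled back by $\det:\mathrm{Bun}_{n,d}\to\mathrm{Bun}_{1,d}$;
* complexes $\mathsf H(E\otimes B)$ and $\mathsf H(E^\vee\otimes B)$;
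* bundles $\mathbb S_\lambda(E_x)$.

For such a complex $\mathcal F$, let $\mathcal F(G\oplus F)$ be its pullback to $T\times U$ by the direct sum map. The pullback of $\mathcal F$ to $\mathcal E$ has a finite filtration with associated graded $\rho^*\mathcal F(G\oplus F)$, since this holds for each factor.

Let $\mathcal P\subset\mathrm{Perf}(T\times U)$ be the thick subcategory generated by the objects $\mathcal R\boxtimes P$, with $\mathcal R$ perfect on $T$ and $P$ polynomial in $F$. It is closed under tensor products and Schur functors. Its objects have nonnegative $F$-weights.

The category $\mathcal P$ contains $\mathsf H(F\otimes\mathcal B)$ for every perfect complex $\mathcal B$ on $T\times C$. To see this, note that $\mathcal O_\Delta\in D^b(C\times C)$ lies in the thick subcategory generated by external products $B\boxtimes B'$. Hence $\mathsf H(F\otimes\mathcal B)$ lies in the thick subcategory generated by the objects $\mathsf H(\mathcal B\otimes B')\boxtimes\mathsf H(F\otimes B)$.

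Call a perfect complex $\mathcal G$ on $T\times U$ *negligible* if $R\Gamma(\mathcal G\otimes\mathcal Y)=0$ for all $\mathcal Y\in\mathcal P$. For example, a complex with strictly positive $F$-weights is negligible. Negligibility is preserved by tensoring with a line bundle from $T$.

Let $\mathcal P_{\mathcal E}$ be the thick subcategory generated by $\rho^*\mathcal P$. It too is closed under tensor products and Schur functors.

**Lemma 3.1.** *Let $\mathcal F$ be tautological, and let $\mathcal A$ be a line bundle on $T\times U$ such that $\mathcal F(G\oplus F)\otimes\mathcal A$ is negligible. Then $R\Gamma(\mathcal E,\mathcal F\otimes\rho^*\mathcal A\otimes\mathcal Y)=0$ for all $\mathcal Y\in\mathcal P_{\mathcal E}$.*

*Proof.* We may replace $\mathcal F$ by its associated graded and take $\mathcal Y\in\rho^*\mathcal P$. Now apply the projection formula. Every summand of (5) lies in $\mathcal P$. ∎

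We will embed stacks of extensions by the following observation.

**(I)** Let $q:\mathcal Y\to\mathcal X$ be proper and representable, and let $\mathcal E\subset\mathcal Y$ be open. If the fibre of $q$ through each point of $\mathcal E$ is one reduced point, then $\mathcal E\to\mathcal X$ is a locally closed immersion. Indeed, it is a proper monomorphism into the complement of $q(\mathcal Y\setminus\mathcal E)$.

### 3.2. Strata of bundles

Suppose that $T$ is open in $\mathrm{Bun}_{n-m,d-f}$, and that $\mu_{\min}(G)>\mu_{\max}(F)$ on $T\times U$. Then $\mathcal E$ is open in the relative Quot scheme of quotients of $E$ of rank $m$ and degree $f$.

For $E$ in the image of $\mathcal E$, the subbundle $G$ is a term of the Harder–Narasimhan filtration. It is therefore the only subsheaf of its rank and degree. The tangent space to the fibre is $\mathrm{Hom}(G,F)=0$. By (I), $\mathcal E$ is a smooth locally closed substack $\Sigma(T,U)\subset\mathrm{Bun}$. Its normal bundle is
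$$\mathcal N=\mathsf H(F\otimes G^\vee)[1].\tag{6}$$

**Proposition 3.2.** *The stratum $\Sigma(T,U)$ is null for a tautological complex $\mathcal F$ if $\mathcal F(G\oplus F)\otimes\mathsf D(F\otimes G^\vee)^{-1}$ is negligible.*

*Proof.* We have $\det\mathcal N=\mathsf D(F\otimes G^\vee)^{-1}$ and $\mathcal N\in\mathcal P_{\mathcal E}$. Apply (N3) and Lemma 3.1. ∎

### 3.3. Strata of pairs

For a pair $(E,s)$, let $F$ be $\operatorname{coker}s$ modulo torsion, and let $G=\ker(E\to F)$. Let $X_{m,f}\subset\mathfrak M$ be the set where $F$ has rank $m\ge1$ and degree $f$.

These sets stratify $\mathfrak M\setminus Q$, ordered by increasing $m$ and then by decreasing $f$. This follows from three facts.

* The bundle $G$ is generically generated by $V^\vee$. So $\mu_{\min}(G)\ge\mu_{\min}(V^\vee)$ when $G\neq0$, and $f$ is bounded above.
* The rank of $\operatorname{coker}s$ is upper semicontinuous.
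* On the locus where this rank is at most $m$, the set $\bigcup_{f'\le f}X_{m,f'}$ is closed. It is the locally finite union of the images of the relative Quot schemes of $\operatorname{coker}s$ of types $(m,f')$, $f'\le f$.

Similarly, the set
$$Y_c=\{(E,s):\ \operatorname{coker}s\text{ has a quotient of positive rank and slope}<c\}$$
is closed. So $X_{m,f}$ is the increasing union of the open subsets $X^{\ge c}_{m,f}=X_{m,f}\setminus Y_c$, on which $\mu_{\min}(F)\ge c$.

**Proposition 3.3.** *Let $\mathcal F$ be tautological and let $U=\mathrm{Bun}^{\ge c}_{m,f}$. Suppose that for every $(T,G)$ the complex*
$$\mathcal F(G\oplus F)\otimes\mathsf D(F\otimes V)\otimes\mathsf D(F\otimes G^\vee)^{-1}\tag{7}$$
*on $T\times U$ is negligible. Then $X^{\ge c}_{m,f}$ is null for $\mathcal F$.*

*Proof.* Choose a quasi-compact open $U'\subset\mathrm{Bun}_{n-m,d-f}$ containing every bundle generically generated by $V^\vee$. Choose $V'=V(D)$ such that $H^1(G\otimes V')=H^1(F\otimes V')=0$ on $U'\times U$.

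Let $T$ be the stack of pairs $(G,s)$ with $G\in U'$ and $s:V'^\vee\to G$ generically surjective. It is open in a vector bundle over $U'$, hence smooth. If $m=n$, it is a point.

The stack of extensions $\mathcal E\to T\times U$ maps to the smooth model $\mathcal M'$. It is open in the relative Quot scheme of $\operatorname{coker}s$ of type $(m,f)$. At a point in its image, the only quotient of that type is $\operatorname{coker}s$ modulo its torsion $\tau$. The tangent space to the fibre is $\mathrm{Hom}(\tau,F)=0$. By (I), $\mathcal E$ is a smooth locally closed substack of $\mathcal M'$. As a set, $\mathcal E\cap\mathfrak M=X^{\ge c}_{m,f}$.

To find the normal bundle, first forget the sections. The relative tangent bundles of $\mathcal E$ and $\mathcal M'$ under these forgetful maps are $\mathsf H(G\otimes V')$ and $\mathsf H(E\otimes V')$. The map from exact sequences to their middle terms has normal complex $\mathsf H(F\otimes G^\vee)[1]$. Hence there is a triangle
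$$\mathsf H(F\otimes V')\to\mathcal N\to\mathsf H(F\otimes G^\vee)[1].$$
Thus $\mathcal N\in\mathcal P_{\mathcal E}$ and $\det\mathcal N=\mathsf D(F\otimes V')\otimes\mathsf D(F\otimes G^\vee)^{-1}$.

The bundle $W$ is an extension of $\mathsf H(F\otimes V'/V)$ by $\mathsf H(G\otimes V'/V)$, so it also lies in $\mathcal P_{\mathcal E}$. Write
$$\textstyle\bigwedge^iW^\vee=\bigwedge^{\operatorname{rk}W-i}W\otimes(\det W)^{-1}.$$
Up to a line bundle from $T$,
$$\det\mathcal N\otimes(\det W)^{-1}\cong\mathsf D(F\otimes V)\otimes\mathsf D(F\otimes G^\vee)^{-1}.$$
By Lemma 3.1, $\mathcal F\otimes\bigwedge^iW^\vee\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N$ has no cohomology on $\mathcal E$, for all $i$ and $j$. Conclude by (N3) and (N4). ∎

## 4. Proof of Theorem C

Throughout this section $H^0(A)=0$. It suffices to treat monomials $P$.

The key property of $\mathcal K_A$ is that it reproduces itself on every stratum. By (2), up to line bundles from $T$,
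$$\mathcal K_A(G\oplus F)\cong\mathsf D(F)^n\otimes\mathsf D(\det F\otimes A)^{-1}\otimes\langle\det F,\det G\rangle^{-1},$$
$$\mathsf D(F\otimes G^\vee)\cong\mathsf D(F)^{n-m}\otimes\langle\det F,\det G\rangle^{-1}.$$
The cross terms cancel. Hence, again up to a line bundle from $T$,
$$\mathcal K_A(G\oplus F)\otimes\mathsf D(F\otimes G^\vee)^{-1}\cong\mathcal K_A(F).\tag{8}$$

For $m<n$ and $f/m<d/n$, let $\Sigma_{m,f}\subset\mathrm{Bun}_{n,d}$ be the locus where the last Harder–Narasimhan quotient has type $(m,f)$. It equals $\Sigma(T,U)$ for $U=\mathrm{Bun}_{m,f}^{\ge f/m}$ and $T=\{\mu_{\min}>f/m\}$. These loci stratify the unstable locus, ordered by decreasing $f/m$ and then by increasing $m$.

**Lemma 4.1.** *Suppose that Theorem C holds in rank $m$, and let $P$ be a monomial on $\mathrm{Bun}_{n,d}$.*

* (a) *If $m<n$, each $\Sigma_{m,f}$ is null for $\mathcal K_A\otimes P$.*
* (b) *If $m\le n$, then for every $V$, each $X_{m,f}$ is null for $\mathcal K_A\otimes\mathsf D(E\otimes V)^{-1}\otimes P$.*

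*Proof.* By the hypothesis and the Künneth formula, $\mathcal K_A(F)$ is negligible on $T\times\mathrm{Bun}^{\ge c}_{m,f}$. Since $P(G\oplus F)\in\mathcal P$, the complex $\mathcal K_A(F)\otimes P(G\oplus F)$ is negligible too.

By (8), this is the complex required in Proposition 3.2, up to a line bundle from $T$. This proves (a). In (b), the factors $\mathsf D(F\otimes V)^{\pm1}$ in (7) cancel, and the same complex remains. So every $X^{\ge c}_{m,f}$ is null by Proposition 3.3, and $X_{m,f}$ is null by (N2). ∎

We now prove Theorem C by induction on $n$. We may assume that $c\le d/n$, since otherwise $\mathrm{Bun}^{\ge c}$ is empty. The complex $\mathcal K_A\otimes P$ has a single weight, and we may assume that this weight is zero.

**Rank one.** Here $\mathcal K_A=\langle E,A\rangle^{-1}$. Let $P=\bigotimes_{i=1}^j\mathsf H(E\otimes B_i)$. The cohomology in question is that of $B_1\boxtimes\dots\boxtimes B_j$ tensored with a line bundle on $\mathrm{Pic}^d(C)\times C^j$. Over $(x_1,\dots,x_j)$, this line bundle restricts to
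$$\langle E,\ A^{-1}(x_1+\dots+x_j)\rangle.$$

The line bundle $A^{-1}(\sum x_i)$ has degree zero, because the weight is zero. It is nontrivial, because $H^0(A)=0$. By autoduality of the Jacobian, it defines a nontrivial, algebraically trivial line bundle on $\mathrm{Pic}^d(C)$. Such a bundle has no cohomology. So the pushforward to $C^j$ vanishes.

**Rank $n\ge2$.** Take for $V$ a *line bundle* with $h:=\chi(E\otimes V)>0$, and put
$$\mathcal F=\mathcal K_A\otimes\mathsf D(E\otimes V)^{-1}\otimes P.$$
This complex has weight $-h<0$. By (4), all of $\mathfrak M$ is null for $\mathcal F$. The open set $\{s\ne0\}$ is stratified by the sets $X_{n-1,f}$, which are null by induction and Lemma 4.1(b). By (N1), the zero section is null.

Let $\mathcal R$ be the weight $h$ summand of $Rp_*R\underline\Gamma_{\{s=0\}}\mathcal O_{\mathfrak M}$. We have shown that
$$R\Gamma(\mathrm{Bun},\mathcal F\otimes\mathcal R)=0.\tag{9}$$

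Over a quasi-compact open substack, represent $\mathsf H(E\otimes V)$ by vector bundles $I^0\to I^1$ of ranks $r_0$ and $r_1$. Then $Rp_*R\underline\Gamma_{\{s=0\}}\mathcal O_{\mathfrak M}$ is a complex with terms
$$\textstyle\bigwedge^i(I^1)^\vee\otimes\det I^0\otimes\operatorname{Sym}^jI^0\qquad\text{in degree } r_0-i.$$
Such a term has weight $r_0+j-i\ge r_0-r_1=h$. Equality holds only for $i=r_1$ and $j=0$. So $\mathcal R\cong\mathsf D(E\otimes V)[-h]$ there, and
$$\mathcal F\otimes\mathcal R\cong\mathcal K_A\otimes P[-h]\quad\text{on every quasi-compact open substack.}\tag{10}$$

Each $\Sigma_{m,f}$ is quasi-compact. By (10), induction and Lemma 4.1(a), it is null for $\mathcal F\otimes\mathcal R$. Hence the complement of $\mathrm{Bun}^{\ge c}$ is null for $\mathcal F\otimes\mathcal R$. Now (9) and (10) give
$$R\Gamma(\mathrm{Bun}^{\ge c},\mathcal K_A\otimes P)[-h]\cong R\Gamma(\mathrm{Bun},\mathcal F\otimes\mathcal R)=0.\qquad∎$$

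## 5. Proof of Theorem A

**Theorem 5.1.** *Let $V$ be any bundle of rank $n+l$, let $H^0(A)=0$, and let $P$ be polynomial. Then restriction*
$$R\Gamma(\mathfrak M,\mathcal L\otimes P)\to R\Gamma(Q,\mathcal L\otimes P)$$
*is an isomorphism.*

*Proof.* We may assume that $P$ is a monomial. By (3), Theorem C and Lemma 4.1(b), all strata $X_{m,f}$ of $\mathfrak M\setminus Q$ are null. Apply (N2). ∎

### Part (1)

The weight of $\mathcal L$ is
$$-l\chi(E)-n\big(d+\deg V+\chi(A)\big)=-\operatorname{vd}Q-n\chi(A).\tag{11}$$
So $\Theta$ has weight $n\,h^1(A)-\operatorname{vd}Z=0$.

Put $z_{i,a}=(S_i^a/S_i^{a-1})^\vee$. Let $\mathcal W_i$ be the quotient of $\mathrm{Hom}(E^\vee_{p_i},V_{p_i})$ by the subbundle of maps that satisfy the Schubert conditions at $p_i$. It has a filtration with graded pieces
$$z_{i,a}\otimes\big(V_{p_i}/V_i^{\,l+a-\lambda^i_a}\big)\cong z_{i,a}^{\oplus(\lambda^i_a+n-a)}.\tag{12}$$
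Let $\mathfrak Z\subset\mathfrak M\times_{\mathrm{Bun}}\mathrm{Bun}^{\rm fl}$ be the derived zero locus of the tautological section of $\mathcal W=\bigoplus_i\mathcal W_i$. By definition, $Z$ is the open part of $\mathfrak Z$ lying over $Q$.

The Koszul complex of $\mathfrak Z$, twisted by $\Theta$, has terms $\Theta\otimes\bigwedge^j\mathcal W^\vee$. By (12), each term is filtered by line bundles
$$\mathcal L\otimes\bigotimes_{i,a} z_{i,a}^{\nu^i_a}\qquad\text{with }\ \nu^i_a+n-a\ge0.$$

Put $\delta=(n-1,\dots,0)$. By Bott's theorem, the pushforward of $\bigotimes_a z_{i,a}^{\nu_a}$ along the flag bundle is either zero or a shift of $\mathbb S_\eta(E_{p_i})$, where $\eta+\delta$ is a rearrangement of $\nu+\delta$. All entries of $\nu+\delta$ are nonnegative, so $\eta$ is a partition. Therefore $\Theta\otimes\bigwedge^j\mathcal W^\vee$ pushes forward to a complex $\mathcal L\otimes P_j$ of weight $-j$, with $P_j$ polynomial.

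Theorem 5.1, applied to each $P_j$, gives $R\Gamma(\mathfrak Z,\Theta)\cong R\Gamma(Z,\Theta)$. By (4), the terms with $j>0$ have no cohomology on $\mathfrak M$, and the term with $j=0$ gives $R\Gamma(\mathrm{Bun}^{\rm fl},\Theta)$. So pullback $R\Gamma(\mathrm{Bun}^{\rm fl},\Theta)\to R\Gamma(\mathfrak Z,\Theta)$ is also an isomorphism. ∎

### Part (2)

Let $V$ and its flags vary. The total space of the resulting family of derived schemes $Z$ parametrizes injections $\iota:S\to V$ of bundles with flags that satisfy the Schubert conditions. Its deformations are governed by the two-term complex
$$\mathcal End^{\rm fl}(S)\oplus\mathcal End^{\rm fl}(V)\to\mathcal Hom^{\rm Sch}(S,V),\qquad(\alpha,\beta)\mapsto\beta\iota-\iota\alpha.$$
The superscripts denote flag-preserving maps and maps satisfying the Schubert conditions.

Since $\iota$ is injective, the cokernel is torsion, so the obstruction space $\mathbb H^2$ vanishes. The total space is therefore smooth and underived. By generic smoothness, $Z$ is smooth of dimension $\operatorname{vd}Z=0$, or empty, for general $V$ and flags.

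The bundle $\Theta$ depends on $V$ and $A$ only through $\det V\otimes A$. We may thus replace $V$ by a general bundle of the same degree, and adjust $A$ so that $\Theta$ does not change. The new $A$ is general of degree $g-1$, so it has no sections. Part (1) now shows that $R\Gamma(\mathrm{Bun}^{\rm fl},\Theta)$ is concentrated in degree $0$.

For the original $V$, part (1) and the virtual Riemann–Roch theorem [FG] give
$$\dim H^0(\mathrm{Bun}^{\rm fl},\Theta)=\chi(Z,\Theta)=\deg[Z]^{\rm vir}.$$
By (12), the Euler class of $\mathcal W_i$ is $\prod_a c_1(z_{i,a})^{\lambda^i_a+n-a}$. It pushes forward along the flag bundle to $s_{\lambda^i}(\xi)$. This gives the formula. ∎

### Part (3)

Deforming $A$ changes neither side, so assume that $H^0(A)=0$. By linearity, take $\varphi(z)=\psi(z_1-1,\dots,z_n-1)$, with $\psi$ symmetric and homogeneous of degree $j$. The right side is then $\int_{[Q]^{\rm vir}}\psi(\xi)$.

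The Chern character of $\varphi(E_x)$ is $\psi(\xi)$ plus terms of higher degree. So for $j\ge\operatorname{vd}Q$, the equality follows from virtual Riemann–Roch.

For $j<\operatorname{vd}Q$, the right side is zero. The class $\varphi(E_x)$ is a linear combination of bundles $\mathbb S_\nu(E_x)$ with $|\nu|\le j$. By (11), each $\mathcal L\otimes\mathbb S_\nu(E_x)$ has negative weight. So the left side is zero by Theorem 5.1 and (4). ∎

## 6. Other levels: Theorem B

### 6.1. A weight criterion

When $N>n+l$, the weights on $X_{m,f}$ have the wrong sign for very negative $f$. We therefore cut the boundary at a slope $c$, and use a different stratification below it. Write $\mu=d/n$. For $F$ of type $(m,f)$ and $G$ of type $(n-m,d-f)$, Riemann–Roch gives
$$-\chi(F\otimes G^\vee)=m\big[n(\mu-\mu(F))+(n-m)(g-1)\big].\tag{13}$$

**Theorem 6.1.** *Let $V$ be any bundle, let $\mathcal F$ be tautological, and let $c<\mu$ be irrational. Assume the following for all bundles $G\oplus F$ of rank $n$ and degree $d$ with $F\ne0$.*

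* (i) *If $\mu_{\min}(F)>c$, every $F$-weight $w$ of $\mathcal F(G\oplus F)$ satisfies $w+\chi(F\otimes V)-\chi(F\otimes G^\vee)>0$.*
* (ii) *If $\mu_{\max}(F)<c$, every $G$-weight $w'$ of $\mathcal F(G\oplus F)$ satisfies $w'+\chi(F\otimes G^\vee)<0$.*

*Then $R\Gamma(\mathfrak M,\mathcal F)\to R\Gamma(Q,\mathcal F)$ is an isomorphism.*

*Proof.* The set $\mathfrak M\setminus(Q\cup Y_c)$ is stratified by the sets $X^{\ge c}_{m,f}$. By (i), the complex (7) has positive $F$-weights, so these strata are null. It remains to show that $Y_c$ is null.

Every $E$ has a unique subbundle $G$, with quotient $F$, such that all Harder–Narasimhan slopes of $G$ exceed $c$ and all those of $F$ are less than $c$. We have $G\ne0$ because $c<\mu$. On $Y_c$ we also have $F\ne0$.

The locus where $F$ has type $(m,f)$ is $\Sigma=\Sigma(T,U)$, where $T=\{\mu_{\min}>c\}$ and $U=\{\mu_{\max}<c\}$. The number $mc-f$ is the maximum of $c\operatorname{rk}F'-\deg F'$ over the quotients $F'$ of $E$. It is upper semicontinuous, takes a discrete set of nonnegative values, and determines $(m,f)$ because $c$ is irrational. So the sets $Y_c\cap p^{-1}\Sigma$ stratify $Y_c$.

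A pair over $\Sigma$ induces a pair $(F,\bar s)$. If $\operatorname{coker}s$ has a quotient of positive rank and slope less than $c$, then it has a semistable one, and $G$ maps to zero in that quotient. So membership in $Y_c$ is a closed condition on $(F,\bar s)$ alone. By (N1), it suffices to prove the following claim.

*Claim. For every open set $O$ of pairs $(F,\bar s)$ with $F\in U$, the set of pairs over $\Sigma$ with $(F,\bar s)\in O$ is null.*

Choose $V'$ such that $H^1(G\otimes V')=H^1(F\otimes V')=0$ on $T\times U$. Choose an open substack $O'$ of the total space of $\mathsf H(F\otimes V')$ over $U$ that cuts out $O$. Let $\mathcal S\subset\mathcal M'$ be the locus where $E\in\Sigma$ and $(F,\bar s)\in O'$. It is smooth, with normal bundle (6).

The map $\mathcal S\to T\times O'$ is a torsor under $\mathsf H(G\otimes V')$, followed by a base change of $\rho$. Filter functions on the torsor by degree, and use (5). We find that
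$$R\Gamma\big(\mathcal S,\ \mathcal F\otimes{\textstyle\bigwedge^i}W^\vee\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N\big)\tag{14}$$
is built by shifts, extensions, summands and filtered colimits from the cohomology on $T\times O'$ of complexes
$$\mathcal F(G\oplus F)\otimes\mathsf D(F\otimes G^\vee)^{-1}\otimes\mathcal Y.$$
Here $\mathcal Y$ is a tensor product of copies of
$$\mathsf H(F\otimes G^\vee),\quad \mathsf H(F\otimes G^\vee\otimes\omega_C),\quad\mathsf H(G\otimes V')^\vee,\quad\mathsf H\big((G\oplus F)\otimes V'/V\big)^\vee.$$

The scalar automorphisms of $G$ act on $T\times O'$. All $G$-weights of $\mathcal Y$ are nonpositive. By (ii), those of the remaining factor are negative. So (14) vanishes, and the claim follows from (N3) and (N4). ∎

### 6.2. Proof of Theorem B

The bundle $\mathcal V$ has weight zero, by the choice of $e$. The least $F$-weight of $\mathbb S_\lambda(G_x\oplus F_x)$ is
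$$\sum_{b>n-m}\lambda_b=\frac mn|\lambda|-\frac1n\sum_{a\le n-m<b}(\lambda_a-\lambda_b)\ \ge\ \frac mn|\lambda|-\frac{m(n-m)}n(\lambda_1-\lambda_n).$$
Hence every $F$-weight $w$ of $\mathcal V(G\oplus F)$ satisfies
$$w\ge lm(\mu-\mu(F))-m(n-m)\sigma/n.$$
Put $\kappa=\frac{n-1}{n}\max\{0,\sigma-n(g-1)\}$. Adding (13) gives
$$w-\chi(F\otimes G^\vee)\ge m\big[(n+l)(\mu-\mu(F))-\kappa\big].\tag{15}$$

Condition (1) says that $(n+l)(\mu-g+1)>\kappa$. Choose an irrational $c>g-1$ with $(n+l)(\mu-c)>\kappa$. Then $c<\mu$.

If $\mu(F)<c$, then (15) is positive. The $G$-weights are the negatives of the $F$-weights, so (ii) holds.

If $\mu(F)>c$, then
$$\chi(F\otimes V)=mN(\mu(F)-g+1)\ge m(n+l)(\mu(F)-g+1).$$
Adding this to (15) gives at least $m[(n+l)(\mu-g+1)-\kappa]$, which is positive. So (i) holds.

Theorem 6.1 and (4) complete the proof. ∎

### 6.3. The conjecture in the form of Ruan and Zhang

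Let $l\ge1$ and $V=\mathcal O^N$.

**The Verlinde side.** Ruan and Zhang define the Verlinde number as the Euler characteristic of the theta bundle on the moduli space of semistable parabolic bundles. When $\lambda^i_1-\lambda^i_n<l$, this equals $\chi(\mathrm{Bun},\mathcal V)$. This is Teleman's quantization theorem [Te, §§8–9], whose argument for $GL_n$ runs as follows.

By Borel–Weil, $\mathcal V$ is the derived pushforward of the theta line bundle on the stack of parabolic bundles with weights $-\lambda^i_a/l$. Stratify the unstable locus by the type of the last parabolic Harder–Narasimhan quotient $F$. As in §3.2, the normal bundle and the functions on each stratum have nonnegative $F$-weights. The theta bundle has $F$-weight $l\operatorname{rk}(F)\,(\mu_{\rm par}(E)-\mu_{\rm par}(F))>0$. So the unstable locus is null. The semistable stack has the same cohomology as its good moduli space.

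For weights with $\lambda^i_1-\lambda^i_n=l$, which the construction in [RZ] excludes, we take $\chi(\mathrm{Bun},\mathcal V)$ as the definition.

**The Grassmannian side.** The insertions in [RZ] are $V_{\nu^i}=\mathbb S_{\nu^i}(E^\vee)$, with $\nu^i$ in the $n\times l$ box. They correspond to $\lambda^i=(-\nu^i_n,\dots,-\nu^i_1)$. We use the exponent $e$ of §1.4, which is the one for which scalars act trivially. The formula for $e$ printed in [RZ] is the one for $\mathbb S_\nu(E)$; for $\mathbb S_\nu(E^\vee)$, the sign of $|\nu|$ must be reversed.

In every rank, Ruan and Zhang prove that for $N\ge n+2l$ the $(\epsilon=0+)$-stable quasimap invariant with these insertions equals the corresponding virtual Euler characteristic on the Quot scheme [RZ, Theorem 1.5 and §6.2]. Combining this with Theorem B gives their conjecture.

**Corollary 6.2.** *For all $n$ and $g$, if $N\ge n+2l$ and (1) holds, then*
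$$\big\langle V_{\nu^1},\dots,V_{\nu^k}\,\big|\,\det(E)^e\big\rangle^{l,\epsilon=0+}_{C,d}$$
*equals the GL Verlinde number $\chi(\mathrm{Bun},\mathcal V)$.*

**The condition $d>n(g-1)$ is not enough.** Take $g=0$, $n=2$, $d=0$, $l=1$, and four insertions $E^\vee$. Both the Quot scheme and the quasimap space are $\mathrm{Gr}(2,N)$. The bundle $\mathcal V$ restricts to
$$(E^\vee)^{\otimes4}\otimes(\det E)^2=\mathcal O^{\oplus2}\oplus\mathbb S_{(1,-1)}(E)^{\oplus3}\oplus\mathbb S_{(2,-2)}(E).$$
By Bott's theorem, its Euler characteristic is $2$ for all $N\ge4$. The $\mathfrak{sl}_2$ fusion rules give Verlinde number $1$. Both sides of (1) equal $6$.

With $l=2$ and six such insertions, the two numbers are $5$ and $4$ for all $N\ge5$. So the failure also occurs for weights strictly below the level.

## 7. Proof of Theorem D

**Part (1).** Apply Theorem 6.1 to $\mathcal F=\mathbb S_\nu(E^\vee_x)$, with $-1<c<0$. The $F$-weights are at least $-m\nu_1$, and the $G$-weights are nonpositive.

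On $\mathbb P^1$, the condition $\mu_{\min}(F)>c$ forces $f\ge0$. Then
$$\chi(F\otimes V)-\chi(F\otimes G^\vee)=(N-n)f+m(d+N-n+m)>m\nu_1.$$
The condition $\mu_{\max}(F)<c$ forces $f\le-m$. Then
$$\chi(F\otimes G^\vee)=nf-md+m(n-m)\le-m(d+m)<0.$$
So (i) and (ii) hold. Since $\mathcal F$ has negative weight, (4) gives the vanishing.

**Part (2).** Let $\mathcal J$ be a line bundle on $\mathrm{Pic}^d(C)$, and let $0\le j<d-n(g-1)$. Put
$$\mathcal F={\det}^*\mathcal J\otimes\mathsf H(E^\vee\otimes B)^{\otimes j}.$$
Its $F$-weights are at least $-j$, and its $G$-weights are nonpositive. Choose an irrational $c$ with $g-1<c<\mu$.

If $\mu(F)<c$, then (13) is positive, which gives (ii). If $\mu(F)>c$, then
$$\chi(F\otimes V)-\chi(F\otimes G^\vee)\ge mn(\mu(F)-g+1)+mn(\mu-\mu(F))=m\big(d-n(g-1)\big)>j,$$
which gives (i). By Theorem 6.1 and (4), we get $R\Gamma(Q,\mathcal F)=0$ for $j>0$, and
$$R\Gamma(\mathrm{Bun},{\det}^*\mathcal J)\cong R\Gamma(Q,\phi^*\mathcal J).\tag{16}$$

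We claim that pullback identifies the left side of (16) with $R\Gamma(\mathrm{Pic}^d,\mathcal J)$. This claim does not involve $N$, and it is unchanged by twisting $E$ by a line bundle. So we may check it using (16) with $N=n$ and $d$ large.

In that case $Q$ is a smooth projective variety. It maps onto $\mathrm{Sym}^dC$ with general fibre $(\mathbb P^{n-1})^d$. By [Ko, Theorem 7.1], a surjection of smooth projective varieties pushes $\mathcal O$ forward to $\mathcal O$, with no higher direct images, if its general fibre is connected and has $H^{>0}(\mathcal O)=0$. Since $\mathrm{Sym}^dC$ is a projective bundle over $\mathrm{Pic}^d$, the claim follows.

Return to the given $N$ and $d$. Line bundles generate the derived category of $\mathrm{Pic}^d$, so
$$R\phi_*\mathcal O_Q=\mathcal O,\qquad R\phi_*\big(\mathsf H(E^\vee\otimes B)^{\otimes j}\big)=0\quad\text{for }0<j<d-n(g-1).$$
Finally, use the triangle
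$$\mathsf H(E^\vee\otimes B)\to R\Gamma(V\otimes B)\otimes\mathcal O_Q\to B^{[d]}.$$
It shows that $R\Gamma(V\otimes B)^{\otimes j}\otimes\mathcal O\to R\phi_*\big((B^{[d]})^{\otimes j}\big)$ is an isomorphism for $j<d-n(g-1)$. This map is equivariant for the symmetric group. Taking isotypic components and then cohomology gives the formula. ∎
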